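# Hyponormal operators have invariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyponormal operator on a complex Hilbert space of dimension greater than one has a nontrivial invariant subspace. More generally, an operator has one whenever the positive and negative parts of its self-commutator have different traces. We also prove that a non-scalar power-bounded operator whose powers do not tend strongly to zero has a nontrivial hyperinvariant subspace.

## 1. Introduction

Unless stated otherwise, $H$ is a separable, infinite-dimensional complex Hilbert space. Operators are bounded and subspaces are closed. An operator $T$ is *hyponormal* if $T^*T-TT^*\ge0$. A subspace is *hyperinvariant* for $T$ if it is invariant under every operator commuting with $T$.

Marcoux, Popov and Radjavi [MPR] studied almost-invariant half-spaces as a weakening of the invariant subspace problem. They also determined the operators that commute, up to finite rank, with the projections of a masa. The weakened problem has a positive answer for every operator [PT, Tc]. In contrast, recent preprints give counterexamples to the invariant subspace problem on Hilbert space [Cl, Ba] and to the hyperinvariant subspace problem [O]. It remains to decide which classical hypotheses force an exactly invariant subspace. We settle two long-standing cases.

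### Previous results

S. Brown proved that subnormal operators have invariant subspaces [B1]. Using Putinar's scalar extension [P], he proved the same for hyponormal operators with thick spectrum, in particular when $R(\sigma(T))\ne C(\sigma(T))$ [B2]. Berger treated sufficiently high powers of hyponormal operators [Be]. Müller and Tomilov [MT] treated hyponormal operators whose spectrum has convex polynomial hull, and they record the general case as open. Guo, Jiang, Wang and Zhu [GJWZ] recently proved that trace-class perturbations of subnormal operators have invariant subspaces.

For power-bounded operators, the basic result is due to Sz.-Nagy and Foias [SF, §II.5]:

> **(SF)** If $T$ is non-scalar and power bounded, and neither $T^n$ nor $T^{*n}$ tends strongly to $0$, then $T$ has a nontrivial hyperinvariant subspace.

To our knowledge, the case where only one of the two sequences fails to tend to zero was known only under additional hypotheses. See [E], [K2] and [SF, Chapter IX].

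### New results

**Theorem A.** *Every hyponormal operator on a complex Hilbert space of dimension greater than one has a nontrivial invariant subspace.*

**Theorem B.** *Let $D_+$ and $D_-$ be the positive and negative parts of $T^*T-TT^*$. If $\operatorname{tr}D_+\ne\operatorname{tr}D_-$ in $[0,\infty]$, then $T$ has a nontrivial invariant subspace. In particular, this holds for $T=S+K$, where $S$ is hyponormal but not normal and $K$ is trace class.*

Together with the normal case in [GJWZ], Theorem B covers all trace-class perturbations of hyponormal operators. Our proofs do not use [GJWZ].

**Theorem C.** *Let $T$ be non-scalar and power bounded. If $T^n$ does not tend strongly to $0$, then $T$ has a nontrivial hyperinvariant subspace.*

Theorems A and B follow from the next two results.

**Theorem D.** *If $XT=NX$, where $N$ is normal and $X$ is nonzero and compact, then $T$ has a nontrivial invariant subspace. If $T$ is also cyclic, it has a nontrivial hyperinvariant subspace.*

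**Theorem E.** *Suppose that $T^*T-TT^*$ is trace class and has positive trace. Then there are a compact set $Z\subset\sigma(T)$ of positive area and a nonzero compact operator $X:H\to L^2(Z,dA)$ such that $XT=M_zX$.*

Here $dA$ is area measure and $M_z$ is multiplication by $z$.

### Origins of the ideas

The iteration in Section 2 follows the pattern of Brown's method. Section 3 combines it with random sampling, as in Maurey's empirical method, and with a uniform integrability argument suggested by Thomson's proof of Brown's theorem [Th].

The determinants in Section 5 are related to those of Carey and Pincus; see [MP]. Regarding them as functions on $\mathbb R^4$ is suggested by the ADHM construction of instantons [ADHM]. We extract a decaying direction as in Raghunathan's proof of Oseledets' theorem [R]. The reciprocal analytic multipliers in Section 7 were suggested by constructions of zero-free noncyclic functions [BHV].

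## 2. An iteration lemma

Let $\mathcal K=\int^\oplus\mathcal K_\omega\,d\mu(\omega)$, and let $X:H\to\mathcal K$ be bounded. For $\xi\in\mathcal K$, write $|\xi|$ for its pointwise norm. Define
$$
m(x,\eta)=\int|Xx|\,|\eta|\,d\mu\qquad(x\in H,\ \eta\in\mathcal K).
$$
Let $\mathcal A_X$ be the unital algebra of operators $S$ on $H$ such that $XS=\widetilde SX$ for some bounded decomposable operator $\widetilde S$. When $\mathcal K=L^2(\mu)$, the decomposable operators are the multiplications by functions in $L^\infty(\mu)$.

**Lemma 2.1.** *Suppose that $X$ is nonzero and not bounded below. Suppose there are $L<\infty$ and $0<\theta<1$ such that, whenever $m=m(x,\eta)>0$, some pair $(x',\eta')$ satisfies*
$$
\|x'-x\|\le L\sqrt m,\qquad \|X^*(\eta'-\eta)\|\le L\sqrt m,\qquad m(x',\eta')\le\theta m. \tag{2.1}
$$
*Then $\mathcal A_X$ has a nontrivial invariant subspace.*

*Proof.* Choose $\eta_0$ with $\|X^*\eta_0\|=1$. Choose a unit vector $x_0$ with $\|Xx_0\|$ so small that $m_0=m(x_0,\eta_0)$ satisfies $L\sqrt{m_0}<1-\sqrt\theta$. Apply (2.1) repeatedly, keeping the pair fixed if $m$ becomes zero. We obtain pairs $(x_n,\eta_n)$ with
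$$
m(x_n,\eta_n)\le\theta^nm_0,\qquad x_n\to x\ne0,\qquad X^*\eta_n\to y\ne0.
$$
For $S\in\mathcal A_X$,
$$
|\langle Sx_n,X^*\eta_n\rangle|=|\langle\widetilde SXx_n,\eta_n\rangle|\le\|\widetilde S\|\,m(x_n,\eta_n)\to0.
$$
Thus the invariant subspace $\overline{\mathcal A_Xx}$ contains $x$ and is orthogonal to $y$. ∎

The sequence $\eta_n$ need not be bounded. Both applications use this freedom.

## 3. Compact intertwiners

**Proposition 3.1.** *If $\mu$ is a finite measure and $X:H\to L^2(\mu)$ is nonzero and compact, then $\mathcal A_X$ has a nontrivial invariant subspace.*

*Proof.* Fix an orthonormal basis $(e_i)_{i\ge1}$ and put $\Sigma(\omega)=\sum_i|Xe_i(\omega)|^2$.

First suppose that $0<\Sigma<\infty$ on a set of positive measure. On that set $Xh(\omega)=\langle h,k(\omega)\rangle$ for a measurable function $k$ with values in $H\setminus\{0\}$. Let $y\ne0$ belong to its essential range. For each $S\in\mathcal A_X$, the vectors $k(\omega)$ and $S^*k(\omega)$ are linearly dependent almost everywhere. Linear dependence is a closed condition, so $S^*y\in\mathbb Cy$. Hence $y^\perp$ is invariant under $\mathcal A_X$.

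We may therefore assume that $\Sigma\in\{0,\infty\}$ almost everywhere. Since $X$ is compact, it is not bounded below, so it suffices to verify (2.1).

Fix $(x,\eta)$ with $m=m(x,\eta)>0$. The measure $d\rho=|Xx||\eta|\,d\mu$ has total mass $m$. On the set $\{Xx\cdot\eta\ne0\}$, define
$$
Jh=\frac{Xh}{Xx},\qquad \ell(E)=X^*\Big(1_E\,|\eta|\,\frac{Xx}{|Xx|}\Big).
$$
Then
$$
\langle h,\ell(E)\rangle=\int_EJh\,d\rho. \tag{3.1}
$$
Choose a subset $\Omega_1$ with $\rho(\Omega_1)\ge3m/4$ on which $|\eta|\le C_0|Xx|$ and $|Je_i|\le C_i$ for all $i$, with finite constants $C_0,C_1,\dots$. For $E\subset\Omega_1$ of positive measure put
$$
q(E)=\|\ell(E)\|\,\rho(E)^{-1/2}.
$$
Since $\|1_E\eta\|^2\le C_0\rho(E)$, the function $q$ is bounded.

**Step 1: choosing sets.** Fix $\delta>0$ with
$$
C_0\delta^2\le\tfrac12,\qquad \delta\|\eta\|\le\sqrt m/16.
$$
We have $|\langle e_i,\ell(E)\rangle|\le C_i\rho(E)$ for $E\subset\Omega_1$. By compactness, $X$ has arbitrarily small norm on $\{e_1,\dots,e_n\}^\perp$ when $n$ is large. Hence there is $B>0$ such that
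$$
\|\ell(E)\|\ge B\rho(E)>0\quad\Longrightarrow\quad\|X\ell(E)\|\le\delta\|\ell(E)\|. \tag{3.2}
$$
For such a set, $\|\ell(E)\|^2\le\|X\ell(E)\|\,\|1_E\eta\|$. Therefore $q(E)^2\le C_0\delta^2\le1/2$.

Call $E\subset\Omega_1$ *good* if $\|\ell(E)\|\ge B\rho(E)>0$ and $q(E')\le2q(E)$ for every $E'\subset E$ of positive measure.

Every subset of $\Omega_1$ of positive measure contains a good set. Indeed, $\sum_i|Je_i|^2=\infty$ almost everywhere on it. So for some $n$ it has a subset $E_0$ of positive measure on which the vector $(Je_1,\dots,Je_n)$ has norm greater than $B+1$ and ranges in a set of diameter at most $1$. By (3.1), $\|\ell(E_0)\|\ge B\rho(E_0)$. Now choose $E\subset E_0$ with
$$
q(E)\ge\max\Big\{q(E_0),\ \tfrac12\sup_{E'\subset E_0}q(E')\Big\}.
$$
Since $\rho(E)\le\rho(E_0)$, this set is good.

By exhaustion, there are finitely many disjoint good sets $E_j$ whose masses $m_j=\rho(E_j)$ satisfy $\sum_jm_j\ge m/2$. Put
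$$
p_j=q(E_j)^2\in(0,\tfrac12],\qquad h_j=\ell(E_j)/p_j.
$$
Then
$$
\|h_j\|^2=m_j/p_j,\qquad\int_{E_j}Jh_j\,d\rho=m_j,\qquad\|Xh_j\|\le\delta\|h_j\|. \tag{3.3}
$$

**Step 2: a uniform gain on each set.** Let $E\subset E_j$ and $h\in H$. Split $E$ according to the signs of the real and imaginary parts of $Jh$. Then (3.1) and goodness give
$$
\int_E|Jh|\,d\rho\le8\|h\|\sqrt{p_j\rho(E)}. \tag{3.4}
$$
Since $|\langle Xh,1_{E_j}\eta\rangle|\le\int_{E_j}|Jh|\,d\rho$, it follows that
$$
\|X^*(1_{E_j}\eta)\|^2\le64p_jm_j. \tag{3.5}
$$
Taking $h=h_j$ and $E=E_j\cap\{|Jh_j|>r\}$ in (3.4) gives $\rho(E)\le64m_j/r^2$. Hence
$$
\int_{E_j}|Jh_j|^{3/2}d\rho\le4\cdot8^{3/2}m_j\le100m_j.
$$
For every complex number $a$,
$$
|1-a|\le1-\operatorname{Re}a+\min\{|a|^2/2,\,2|a|\}\le1-\operatorname{Re}a+|a|^{3/2}.
$$
Set $t=1/40000$. For $t/2\le\tau\le t$, we conclude that
$$
\int_{E_j}|1-\tau Jh_j|\,d\rho\le(1-\tau+100\tau^{3/2})m_j\le(1-t/4)m_j. \tag{3.6}
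$$

**Step 3: random sampling.** Let $b_j$ be independent $\{0,1\}$-valued random variables with $\mathbb Eb_j=p_j$. Define
$$
x'=x-t\sum_j(b_j-p_j)h_j,\qquad
\eta'=\eta+\sum_j\Big(\frac{b_j}{p_j}-1\Big)1_{E_j}\eta.
$$
By independence, (3.3) and (3.5),
$$
\mathbb E\|x'-x\|^2\le m,\qquad\mathbb E\|X^*(\eta'-\eta)\|^2\le64m. \tag{3.7}
$$
The function $s=(\sum_ip_i|Xh_i|^2)^{1/2}$ satisfies $\|s\|_{L^2(\mu)}\le\delta\sqrt m$. At a point of $E_j$,
$$
\mathbb E\big(|Xx'||\eta'|\big)=|\eta|\,\mathbb E\big(|Xx'|\ \big|\ b_j=1\big)
\le|\eta|\big(|Xx-t(1-p_j)Xh_j|+ts\big).
$$
Outside $\bigcup_jE_j$, the same expectation is at most $|\eta|(|Xx|+ts)$. Integrating and using (3.6), we get
$$
\mathbb E\,m(x',\eta')\le m-\frac t4\sum_jm_j+t\delta\sqrt m\,\|\eta\|\le(1-c)m,
$$
where $c=t/16$. Together with (3.7), this shows that some outcome satisfies
$$
m(x',\eta')+\frac c{130}\Big(\|x'-x\|^2+\|X^*(\eta'-\eta)\|^2\Big)\le(1-c/2)m.
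$$
This gives (2.1) with the absolute constants $\theta=1-c/2$ and $L=\sqrt{130/c}$. ∎

**Proof of Theorem D.** Compose $X$ with the projection onto a suitable singly generated reducing subspace of $N$. We may thus assume that $N=M_z$ on $L^2(\mu)$, with $\mu$ finite. Then $T\in\mathcal A_X$, and Proposition 3.1 applies.

Suppose that $x_0$ is cyclic for $T$. Every $Xh$ vanishes almost everywhere on $\{Xx_0=0\}$, so we discard that set. Let $S$ commute with $T$ and put $a=XSx_0/Xx_0$. The identity $XSh=aXh$ holds for $h=p(T)x_0$, with $p$ a polynomial. By density it holds for all $h$. Therefore
$$
\|a^nXx_0\|\le\|X\|\,\|S\|^n\|x_0\|\qquad(n\ge1),
$$
and $|a|\le\|S\|$ almost everywhere. Thus $\mathcal A_X$ contains the commutant of $T$. ∎

## 4. Two lemmas from potential theory

Write points of $\mathbb R^4=\mathbb C^2$ as $(z,w)$, and put
$$
\varepsilon=|w|^2,\qquad\Pi=\{w=0\},\qquad\Omega=\mathbb C^2\setminus\Pi.
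$$
Subharmonicity and superharmonicity refer to the Laplacian on $\mathbb R^4$.

**Lemma 4.1.** *Let $v=v(z,\varepsilon)\ge0$ be continuous and superharmonic on $\Omega$. For almost every $z$, the ratio $v(z,\varepsilon)/\log(1/\varepsilon)$ has a finite limit as $\varepsilon\downarrow0$.*

*Proof.* The plane $\Pi$ is polar. A nonnegative superharmonic function extends superharmonically across a closed polar set, and by Riesz's theorem it is locally a Newtonian potential plus a harmonic function [AG, Chapters 4 and 5].

Restrict $z$ to a bounded disc and average this representation over rotations of $w$. For a finite positive measure $\sigma$ and small $\varepsilon$, we obtain
$$
v(z,\varepsilon)=O(1)+\int
\frac{d\sigma(z',w')}{\sqrt{\big(r^2+(\sqrt\varepsilon-|w'|)^2\big)\big(r^2+(\sqrt\varepsilon+|w'|)^2\big)}},
\qquad r=|z-z'|.
$$
The kernel equals $(r^2+\varepsilon)^{-1}$ when $w'=0$. It is always at most $r^{-1}(r^2+\varepsilon)^{-1/2}$.

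For a finite positive measure $\tau$ on $\mathbb C$, the limit
$$
a_\tau(z)=\lim_{r\downarrow0}r^{-2}\tau\{z':|z'-z|<r\}
$$
exists and is finite almost everywhere, and $\int a_\tau\,dA\le\pi\tau(\mathbb C)$. At such points, integration by parts shows that both
$$
\int\frac{d\tau(z')}{r^2+\varepsilon}\qquad\text{and}\qquad\int\frac{d\tau(z')}{r\sqrt{r^2+\varepsilon}}
$$
equal $(a_\tau(z)+o(1))\log(1/\varepsilon)$.

Let $\tau_0$ be the projection of $\sigma|_\Pi$ to the $z$-plane. For $n\ge1$, let $\tau_n$ be the projection of $\sigma|_{\{0<|w'|<1/n\}}$. The part of $\sigma$ on $\{|w'|\ge1/n\}$ makes a bounded contribution as $\varepsilon\downarrow0$. So, for almost every $z$, the lower and upper limits of the ratio lie between $a_{\tau_0}(z)$ and $a_{\tau_0}(z)+a_{\tau_n}(z)$. The measures $\tau_n$ decrease to zero, so $a_{\tau_n}\downarrow0$ almost everywhere. ∎

**Lemma 4.2.** *Let $u=u(z,\varepsilon)\ge0$ be continuous and subharmonic on $\Omega$. Assume that:*

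1. *$u\to0$ as $|z|^2+\varepsilon\to\infty$;*
2. *$u\le C\log(1/\varepsilon)$ for $\varepsilon\le1/2$;*
3. *$u(z,\varepsilon)/\log(1/\varepsilon)\to0$ as $\varepsilon\downarrow0$, for almost every $z$.*

*Then $u=0$.*

*Proof.* Let $\widetilde u(z,\varepsilon)$ be the average of $u(\cdot,\varepsilon)$ over the unit disc centred at $z$. It is subharmonic on $\Omega$ and tends to zero at infinity. By dominated convergence, $\widetilde u=o(\log(1/\varepsilon))$ uniformly for bounded $z$.

For $\delta>0$, the subharmonic function $\widetilde u-\delta\log(R/\varepsilon)$ on $\Omega\cap\{|z|^2+\varepsilon<R\}$ therefore tends to $-\infty$ at $\Pi$. The maximum principle gives
$$
\widetilde u(z,\varepsilon)\le\delta\log(R/\varepsilon)+\sup_{|z'|^2+\varepsilon'=R}\widetilde u(z',\varepsilon').
$$
Let $\delta\downarrow0$ and then $R\to\infty$. We get $\widetilde u=0$, and hence $u=0$. ∎

## 5. Proof of Theorem E

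Write $T^*T-TT^*=D=D_+-D_-$. Put $\Gamma_\pm=D_\pm^{1/2}$ and $T_z=T-z$. For $\varepsilon>0$ define
$$
R_+=(T_zT_z^*+\varepsilon)^{-1},\qquad R_-=(T_z^*T_z+\varepsilon)^{-1},
$$
$$
G=(T_zT_z^*+D_++\varepsilon)^{-1}=(T_z^*T_z+D_-+\varepsilon)^{-1},
$$
$$
F_\pm=I+\Gamma_\pm R_\pm\Gamma_\pm,\qquad f_\pm=\log\det F_\pm\ge0.
$$
The operators $\Gamma_\pm$ are Hilbert–Schmidt, so $F_\pm-I$ are smooth trace-class valued functions on $\Omega$. The resolvent identity $R_\pm-G=GD_\pm R_\pm$ gives
$$
F_\pm^{-1}=I-\Gamma_\pm G\Gamma_\pm,\qquad G\Gamma_\pm=R_\pm\Gamma_\pm F_\pm^{-1}, \tag{5.1}
$$
and
$$
Q_\pm:=R_\pm-G=R_\pm\Gamma_\pm F_\pm^{-1}\Gamma_\pm R_\pm\ge0. \tag{5.2}
$$

We will find directions in which $F_+^{-1}$ decays like a power of $\varepsilon$. These directions will produce the intertwiner.

### 5.1. Differential inequalities

Let $\partial_1=\partial_z$ and $\partial_2=\partial_w$. One quarter of the Laplacian is $\mathcal L=\sum_j\bar\partial_j\partial_j$. On functions of $(z,\varepsilon)$,
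$$
\mathcal L=\bar\partial_z\partial_z+\partial_\varepsilon\,\varepsilon\,\partial_\varepsilon.
$$
Each $Y\in\{R_+,R_-,G\}$ satisfies
$$
\partial_zY=YT_z^*Y,\qquad\bar\partial_zY=YT_zY,\qquad\partial_\varepsilon Y=-Y^2.
$$
Therefore
$$
\mathcal LY=Y\big(T_zYT_z^*+T_z^*YT_z+2\varepsilon Y-2I\big)Y.
$$
Since $T_zR_-T_z^*+\varepsilon R_+=I=T_z^*R_+T_z+\varepsilon R_-$, this becomes
$$
\mathcal LY=Y\Big[T_z(Y-R_-)T_z^*+\varepsilon(Y-R_-)+T_z^*(Y-R_+)T_z+\varepsilon(Y-R_+)\Big]Y. \tag{5.3}
$$
In particular, $\mathcal LG\le0$.

**Lemma 5.1.** *For all $x\in H$ and $\varepsilon>0$,*
$$
\int_{\mathbb C}\varepsilon\|G(z,\varepsilon)x\|^2\,dA(z)\le\pi\|x\|^2.
$$

*Proof.* Call the integral $\Phi(\varepsilon)$. We have
$$
\|G\|\le\big(\varepsilon+(|z|-\|T\|)_+^2\big)^{-1}.
$$
This bound permits differentiation under the integral and gives $\limsup_{\varepsilon\to\infty}\Phi(\varepsilon)\le\pi\|x\|^2$. Since $\varepsilon G^2=-\varepsilon\partial_\varepsilon G$ and $\mathcal LG\le0$,
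$$
\Phi'(\varepsilon)\ge\int_{\mathbb C}\bar\partial_z\partial_z\langle Gx,x\rangle\,dA=0.
$$
The last equality follows from Green's formula, because $\|\nabla_zG\|=O(|z|^{-3})$. Thus $\Phi$ is nondecreasing, and the estimate follows. ∎

From now on write $F=F_+$ and $\Gamma=\Gamma_+$. Let $\beta_1\ge\beta_2\ge\dots\ge1$ be the numbers obtained by adding $1$ to the singular values of $F-I$. Put $u_0=0$ and
$$
u_k=\sum_{i=1}^k\log\beta_i=\sup_V\log\det(V^*FV),
$$
where $V$ ranges over the isometries $\mathbb C^k\to H$. These functions are continuous on $\Omega$, and $u_k\uparrow f_+$.

**Lemma 5.2.** *For every $k\ge0$, both $u_k-f_+$ and $u_k-f_-$ are subharmonic on $\Omega$.*

*Proof.* By (5.3),
$$
\mathcal LF=\Gamma R_+\big[T_z(Q_+-Q_-)T_z^*+\varepsilon(Q_+-Q_-)\big]R_+\Gamma.
$$
By (5.2),
$$
\sum_j(\bar\partial_jF)F^{-1}(\partial_jF)=\Gamma R_+\big[T_zQ_+T_z^*+\varepsilon Q_+\big]R_+\Gamma.
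$$
Hence
$$
\mathcal LF-\sum_j(\bar\partial_jF)F^{-1}(\partial_jF)=-W,\qquad
W=\Gamma R_+\big[T_zQ_-T_z^*+\varepsilon Q_-\big]R_+\Gamma\ge0. \tag{5.4}
$$
Multiply by $F^{-1}$ and take traces. This gives $\mathcal Lf_+=-\kappa$, where
$$
\kappa=\operatorname{tr}(F^{-1}W)=\operatorname{tr}(Q_+T_zQ_-T_z^*)+\varepsilon\operatorname{tr}(Q_+Q_-)\ge0.
$$
Replacing $(T,z)$ by $(T^*,\bar z)$ interchanges the signs and leaves $\kappa$ unchanged. So $\mathcal Lf_-=-\kappa$ as well. This proves the case $k=0$.

Fix an isometry $V:\mathbb C^k\to H$ and put $F_V=V^*FV$. The operator $F^{1/2}VF_V^{-1}V^*F^{1/2}$ is an orthogonal projection, so $VF_V^{-1}V^*\le F^{-1}$. Since $\bar\partial_jF=(\partial_jF)^*$, equation (5.4) yields
$$
\mathcal LF_V-\sum_j(\bar\partial_jF_V)F_V^{-1}(\partial_jF_V)\ge-V^*WV.
$$
It follows that
$$
\mathcal L\log\det F_V\ge-\operatorname{tr}(VF_V^{-1}V^*W)\ge-\kappa.
$$
Thus $\log\det F_V-f_\pm$ is subharmonic. The supremum over $V$ is continuous, so it is also subharmonic. ∎

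### 5.2. A gap between growth exponents

**Lemma 5.3.** *For almost every $z$, all the limits*
$$
\lambda_k(z)=\lim_{\varepsilon\downarrow0}\frac{\log\beta_k(z,\varepsilon)}{\log(1/\varepsilon)}
$$
*exist, and $\sum_k\lambda_k(z)<\infty$. Moreover, $\lambda_1>0$ on a subset of $\sigma(T)$ of positive area.*

*Proof.* The functions $v_k=f_+-u_k$ are nonnegative and superharmonic, and $\log\beta_k=v_{k-1}-v_k$. Lemma 4.1 gives the limits. Applied to $v_0=f_+$, it also shows that their sum is finite.

Suppose that $\lambda_1=0$ almost everywhere. We have
$$
0\le(u_k-f_-)_+\le k\log\beta_1\le k\log\Big(1+\frac{\|D\|}{\varepsilon+(|z|-\|T\|)_+^2}\Big).
$$
Lemma 4.2 therefore applies to $(u_k-f_-)_+$, and gives $u_k\le f_-$. Letting $k\to\infty$, we get $f_+\le f_-$. But
$$
\lim_{\varepsilon\to\infty}\varepsilon f_\pm(0,\varepsilon)=\operatorname{tr}D_\pm,
$$
which contradicts $\operatorname{tr}D>0$.

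Finally, if $z\notin\sigma(T)$, then $F(z,\varepsilon)$ stays bounded as $\varepsilon\downarrow0$, so $\lambda_1(z)=0$. ∎

Put $\varepsilon_n=2^{-n}$, $F_n(z)=F(z,\varepsilon_n)$ and $G_n(z)=G(z,\varepsilon_n)$.

At almost every point where $\lambda_1>0$, summability gives an index $k$ with $\lambda_k>\lambda_{k+1}$. Hence there are integers $k,n_0\ge1$ and rationals $a>b>0$ such that the compact set
$$
Z=\big\{z\in\sigma(T):\ \beta_k(z,\varepsilon_n)\ge2^{an}\text{ and }\beta_{k+1}(z,\varepsilon_n)\le2^{bn}\text{ for all }n\ge n_0\big\}
$$
has positive area. Put $\gamma=2^{-(a-b)/2}<1$. Below, $n\ge n_0$, and constants $C$ are independent of $n$ and of $z\in Z$.

**Lemma 5.4.** *There is a norm-continuous family of rank-$k$ orthogonal projections $P(z)$, $z\in Z$, such that*
$$
\|F_n(z)^{-1/2}P(z)\|\le C\gamma^n.
$$

*Proof.* Let $P_n(z)$ be the spectral projection for the $k$ largest eigenvalues of $F_n(z)$. The spectral gap makes it continuous on $Z$. Since $F_{n+1}\ge F_n$, every $v\in\operatorname{ran}P_n$ satisfies
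$$
2^{-b(n+1)}\|(I-P_{n+1})v\|^2\le\langle F_{n+1}^{-1}v,v\rangle\le\langle F_n^{-1}v,v\rangle\le2^{-an}\|v\|^2.
$$
The projections have equal finite rank, so
$$
\|P_{n+1}-P_n\|=\|(I-P_{n+1})P_n\|\le C\gamma^n.
$$
They converge uniformly to a rank-$k$ projection $P$, with $\|P-P_n\|\le C\gamma^n$. As $F_n\ge I$,
$$
\|F_n^{-1/2}P\|\le\|F_n^{-1/2}P_n\|+\|P-P_n\|\le2^{-an/2}+C\gamma^n.\qquad∎
$$

### 5.3. The intertwiner

By separability, there is a unit vector $d$ such that $P(z)d\ne0$ on a subset of $Z$ of positive area. Define
$$
g_n(z)=G_n(z)\Gamma P(z)d,\qquad(X_nx)(z)=\langle x,g_n(z)\rangle.
$$
Each $g_n$ is continuous on $Z$, so $X_n:H\to L^2(Z,dA)$ is Hilbert–Schmidt.

By (5.1), $g_n=R_+\Gamma F_n^{-1}Pd$, with $R_+$ evaluated at $(z,\varepsilon_n)$. Hence
$$
\begin{aligned}
\|T_z^*g_n\|^2+\varepsilon_n\|g_n\|^2
&=\langle(F_n-I)F_n^{-1}Pd,\,F_n^{-1}Pd\rangle\\
&\le\langle F_n^{-1}Pd,Pd\rangle\le C\gamma^{2n}.
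\end{aligned} \tag{5.5}
$$
The identity $G_{n+1}-G_n=\varepsilon_{n+1}G_nG_{n+1}$ now gives
$$
|(X_{n+1}x-X_nx)(z)|=\varepsilon_{n+1}|\langle G_n(z)x,g_{n+1}(z)\rangle|\le C\gamma^n\sqrt{\varepsilon_n}\,\|G_n(z)x\|.
$$
By Lemma 5.1, $\|X_{n+1}-X_n\|\le C\gamma^n$. Thus $X_n$ converges in norm to a compact operator $X$.

By (5.5),
$$
(X_nTx)(z)-z(X_nx)(z)=\langle x,T_z^*g_n(z)\rangle\to0
$$
uniformly on $Z$. Hence $XT=M_zX$. Finally, (5.1) and Lemma 5.4 give
$$
(X_n\Gamma d)(z)=\langle d,(I-F_n(z)^{-1})P(z)d\rangle\to\|P(z)d\|^2
$$
uniformly on $Z$. Therefore $X\Gamma d\ne0$. This proves Theorem E. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem B.** Passing to $T^*$ if necessary, assume that $\operatorname{tr}D_-<\operatorname{tr}D_+$. In particular, $\operatorname{tr}D_-$ is finite. We may assume that $T$ has a cyclic vector $x$, since otherwise any nonzero vector generates a nontrivial invariant subspace.

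The argument of Berger–Shaw and Voiculescu [BS, V] shows that $\operatorname{tr}D_+$ is also finite. Let $P_n$ now denote the orthogonal projection onto $\operatorname{span}\{x,Tx,\dots,T^{n-1}x\}$. Then $P_n\uparrow I$, and $(I-P_n)TP_n$ has rank at most one. With $\|\cdot\|_2$ the Hilbert–Schmidt norm,
$$
\operatorname{tr}\big(P_n(D_+-D_-)P_n\big)=\|(I-P_n)TP_n\|_2^2-\|(I-P_n)T^*P_n\|_2^2\le\|T\|^2.
$$
Hence $\operatorname{tr}D_+\le\|T\|^2+\operatorname{tr}D_-$. The self-commutator is therefore trace class with positive trace. Theorems E and D give a nontrivial invariant subspace.

If $T=S+K$ as in the statement, then
$$
[T^*,T]=[S^*,S]+[S^*,K]+[K^*,S]+[K^*,K].
$$
The first term on the right is positive and nonzero. The other terms are trace class and have trace zero. Thus $\operatorname{tr}D_-<\infty$ and $\operatorname{tr}D_+-\operatorname{tr}D_-=\operatorname{tr}[S^*,S]>0$. ∎

**Proof of Theorem A.** The finite-dimensional and nonseparable cases are elementary, and the normal case follows from the spectral theorem. In the remaining case $D_-=0$ and $D_+\ne0$, so Theorem B applies. ∎

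The last assertion of Theorem D also shows that every cyclic hyponormal operator on $H$ has a nontrivial hyperinvariant subspace.

## 7. Proof of Theorem C

Let $M=\sup_{n\ge0}\|T^n\|$. By (SF), we may assume that $T^{*n}\to0$ strongly.

### 7.1. The unitary asymptote

We recall the standard construction [K1]. Fix a Banach limit and complete $H$, modulo null vectors, in the semi-inner product $\operatorname{LIM}_n\langle T^nx,T^ny\rangle$. The operator $T$ induces an isometry on this completion. Let $U$, acting on $\mathcal K$, be its minimal unitary extension, and let $X:H\to\mathcal K$ be the natural map. Then
$$
\|X\|\le M,\qquad XT=UX,\qquad\overline{\bigcup_{j\ge0}U^{-j}XH}=\mathcal K.
$$
Since $\limsup_n\|T^nh\|\le M\|T^jh\|$ for every $j$,
$$
\limsup_n\|T^nh\|\le M\|Xh\|. \tag{7.1}
$$
In particular, $X\ne0$.

Represent $U$ as multiplication by $\zeta$ on $\mathcal K=\int_{\mathbb T}^\oplus\mathcal K_\zeta\,d\mu(\zeta)$. If $S$ commutes with $T$, then $\|XSh\|\le\|S\|\|Xh\|$. So $U^{-j}Xh\mapsto U^{-j}XSh$ defines a bounded operator commuting with $U$, and such an operator is decomposable. Thus $\mathcal A_X$ contains the commutant of $T$.

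If $X$ is bounded below, then $T$ is similar to an isometry. This isometry is not unitary, because $T^{*n}\to0$ strongly. The range of $T$ is then a nontrivial hyperinvariant subspace. So we may assume that $X$ is not bounded below, and it remains to verify (2.1).

We use two facts.

**(a)** *Given $\xi\in\mathcal K$ and $\delta>0$, for all large $n$ there is $h\in H$ with*
$$
\|Xh-U^n\xi\|<\delta,\qquad\|h\|<M\|\xi\|+\delta.
$$
To see this, approximate $\xi$ within $\delta/(2M)$ by a vector $U^{-j}Xh_0$. Take $h=T^{n-j}h_0$ and use (7.1).

**(b)** *For every $\eta\in\mathcal K$, we have $X^*U^{-n}\eta=T^{*n}X^*\eta\to0$.*

### 7.2. Verification of (2.1)

Fix $(x,\eta)$ with $m=m(x,\eta)>0$. Put $\xi_0=Xx$, $\eta_0=\eta$ and $\varrho=|\xi_0||\eta_0|$. We will change $\xi_0$ and $\eta_0$ without changing the product of their pointwise norms, and then delete the second vector wherever it has become the smaller one.

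Let $v_1,v_2,\dots$ be independent and uniformly distributed on $\mathbb T$, and put $W_i=\prod_{l=1}^i|1+v_l/2|$, with $W_0=1$. Then $\log W_i$ is a nondegenerate random walk with bounded steps of mean zero. Hence $\sup_iW_i=\infty$ almost surely. It follows that
$$
p_N(\zeta)=\mathbb P\Big(\max_{0\le i\le N}W_i^2|\xi_0(\zeta)|<|\eta_0(\zeta)|\Big)
$$
tends to zero wherever $\varrho>0$. Fix $N$ with $\int p_N\varrho\,d\mu\le m/8$. A small number $\delta>0$ will be chosen last.

Let $\omega_1,\dots,\omega_N$ be independent and uniformly distributed on $\mathbb T$. Suppose that $\xi_{i-1}$ and $\eta_{i-1}$ have been defined as functions of $\omega_1,\dots,\omega_{i-1}$. Put
$$
E_i=\{|\xi_{i-1}|<|\eta_{i-1}|\}.
$$
By (a) and (b), choose $n_i\ge1$ and $h_i\in H$ such that
$$
\|Xh_i-\tfrac12U^{n_i}1_{E_i}\xi_{i-1}\|<\delta,\qquad
\|h_i\|<\tfrac M2\|1_{E_i}\xi_{i-1}\|+\delta, \tag{7.2}
$$
$$
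\sup_{n\ge n_i}\|X^*U^{-n}1_{E_i}\eta_{i-1}\|<\delta. \tag{7.3}
$$
To make these choices measurable, take the first admissible pair in a fixed enumeration, with $h_i$ drawn from a countable dense set. Put $a_i(\zeta)=\omega_i\zeta^{n_i}$ and define
$$
\xi_i=(1+\tfrac12a_i1_{E_i})\xi_{i-1},\qquad
\eta_i=(1+\tfrac12\bar a_i1_{E_i})^{-1}\eta_{i-1}.
$$
Then $|\xi_i||\eta_i|=\varrho$, and the sets $E_i$ decrease. Define $E_{N+1}$ by the same formula.

The integer $n_i$ is chosen before $\omega_i$. So for each fixed $\zeta$, the variables $a_i(\zeta)$ are independent and uniformly distributed on $\mathbb T$. Therefore
$$
\mathbb P(\zeta\in E_{N+1})=p_N(\zeta).
$$
Set
$$
x'=x+\sum_{i=1}^N\omega_ih_i,\qquad\eta'=1_{E_{N+1}}\eta_N.
$$

*The value of $m(x',\eta')$.* By (7.2), $\|Xx'-\xi_N\|\le N\delta$. Also $\|\eta_N\|\le2^N\|\eta\|$. Hence
$$
\mathbb E\,m(x',\eta')\le m/8+N2^N\delta\|\eta\|. \tag{7.4}
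$$

*The change in $X^*\eta$.* We have
$$
\eta_i-\eta_{i-1}=\sum_{l\ge1}(-\bar\omega_i/2)^lU^{-ln_i}1_{E_i}\eta_{i-1}.
$$
So (7.3) gives $\|X^*(\eta_i-\eta_{i-1})\|\le\delta$. Outside $E_{N+1}$ we have $|\eta_N|^2\le\varrho$, and thus $\|\eta_N-\eta'\|\le\sqrt m$. Therefore
$$
\|X^*(\eta'-\eta)\|\le N\delta+M\sqrt m. \tag{7.5}
$$

*The change in $x$.* On $E_i$ we have $|\xi_{i-1}|^2\le\varrho$, and hence $|\xi_i|^2\le9\varrho/4$. Nothing changes at a point after it leaves these sets, so $|\xi_N|^2\le9\varrho/4$ on $E_1$. The increments $\xi_i-\xi_{i-1}$ are martingale differences supported on $E_1$. Thus
$$
\sum_i\mathbb E\|\xi_i-\xi_{i-1}\|^2\le\mathbb E\|1_{E_1}\xi_N\|^2\le\tfrac94m.
$$
The vectors $\omega_ih_i$ are also martingale differences. By (7.2),
$$
\mathbb E\|x'-x\|^2=\sum_i\mathbb E\|h_i\|^2\le\tfrac92M^2m+2N\delta^2. \tag{7.6}
$$

Choose $\delta$ so small that the right sides of (7.4), (7.5) and (7.6) are at most $m/6$, $2M\sqrt m$ and $5M^2m$, respectively. By Markov's inequality, each of the events
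$$
m(x',\eta')>m/2,\qquad\|x'-x\|>4M\sqrt m
$$
has probability at most $1/3$. Some outcome therefore satisfies (2.1) with $\theta=1/2$ and $L=4M$. Lemma 2.1 completes the proof. ∎

**Remark.** These arguments do not settle the case of a general trace-class self-commutator of trace zero, or the case of a general compact self-commutator.
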